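\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}
\title{Maximal regularity for the fractional $p$-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Calder\'on--Zygmund theorem of maximal order for $(-\Delta_p)^su=f$. For $p\ge2$, $s\in(0,1)$ and $1<\gamma\le2$, local weak solutions satisfy
\[
f\in L^\gamma_{\loc}\quad\Longrightarrow\quad u\in F^{\frac{sp}{p-1}}_{\gamma(p-1),\,2(p-1),\,\loc},
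\]
and a weak type estimate holds for measure data. If $s<\frac{p-1}p$, the implication holds for all $\gamma\in(1,\infty)$ and is an equivalence. In the whole space, for every $p>1$, we show that $(-\Delta_p)^su$ controls each operator obtained by multiplying the kernel with a bounded function of $x-y$. This holds in $L^\gamma$, $1<\gamma\le2$, and in weak $L^1$, with constants independent of $n$, $s$ and $p$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega$ be a bounded open subset of $\R^n$, $n\ge2$, and let $s\in(0,1)$, $p>1$. This paper concerns the equation
\begin{equation}\label{eq}
(-\Delta_p)^su=f\quad\text{in }\Omega .
\end{equation}
With $J(a):=|a|^{p-2}a$ and $\mathrm d\nu(h):=|h|^{-n-sp}\dd h$, the operator is the superposition
\[
(-\Delta_p)^su=\mathrm{p.v.}\int_{\R^n}\Lambda_hu\dd\nu(h),\qquad
\Lambda_hu(x):=J\big(u(x)-u(x+h)\big)+J\big(u(x)-u(x-h)\big).
\]
It has order $sp$ and is homogeneous of degree $p-1$. Therefore a datum in a Lebesgue space can produce at most
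\[
\sigma:=\frac{sp}{p-1}
\]
derivatives of $u$. The known estimates stop short of this order, and our main result attains it. We measure it by the square function
\[
\mathcal G_Ru(x):=\bigg[\int_0^R\Big(r^{-sp}\fint_{B_r(0)}|u(x+h)+u(x-h)-2u(x)|^{p-1}\dd h\Big)^2\frac{\mathrm dr}r\bigg]^{\frac12},
\]
whose $L^\gamma$-norm describes the Triebel--Lizorkin space $F^\sigma_{\gamma(p-1),2(p-1)}$. The remaining notation is explained in \S\,\ref{S:prelim}.

\begin{theorem}\label{thm:main}
Let $p\ge2$ and $s\in(0,1)$. Assume that $1<\gamma\le2$, or that $1<\gamma<\infty$ and $\sigma<1$. Then every local weak solution to \eqref{eq} with $f\in L^\gamma_\loc(\Omega)$ satisfies
\begin{equation}\label{F}
u\in F^{\sigma}_{\gamma(p-1),\,2(p-1),\,\loc}(\Omega).
\end{equation}
Moreover, with $c=c(n,p,s,\gamma)$ we have for any ball $B_{4R}\Subset\Omega$
\begin{equation}\label{est:main}
\bigg[\fint_{B_R}(\mathcal G_Ru)^\gamma\dd x\bigg]^{\frac1\gamma}\le c\bigg[\fint_{B_{4R}}|f|^\gamma\dd x\bigg]^{\frac1\gamma}+c\,\mathbf E,
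\end{equation}
where
\[
\mathbf E:=\frac1{R^{sp}}\bigg[\fint_{B_{4R}}|u-(u)_{B_{4R}}|^{p-1}\dd x+\Tail\big(u-(u)_{B_{4R}};B_{4R}\big)^{p-1}\bigg].
\]
If only $f\in L^1_\loc(\Omega)$, then for any $s\in(0,1)$, with $c=c(n,p,s)$,
\begin{equation}\label{est:weak}
\sup_{\lambda>0}\lambda\,\frac{|B_R\cap\{\mathcal G_Ru>\lambda\}|}{|B_R|}\le c\fint_{B_{4R}}|f|\dd x+c\,\mathbf E .
\end{equation}
Conversely, if $\sigma<1$, $1<\gamma<\infty$ and $u\in W^{s,p}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ satisfies \eqref{F}, then $(-\Delta_p)^su\in L^\gamma_\loc(\Omega)$.
\end{theorem}

For $p=2$ the space in \eqref{F} is the Bessel potential space $H^{2s,\gamma}_\loc$, as in the linear theory. For $p>2$ and $\sigma<1$ the theorem identifies the local $L^\gamma$-domain of the nonlinear operator, which turns out to be a linear space.

The second result covers all $p>1$. It corresponds to the bound of all second derivatives by the Laplacian. For a measurable function $m$ with compact support in $\R^n\setminus\{0\}$ and $|m|\le1$ we let
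\[
\mathcal L_mu:=\int_{\R^n}m(h)\Lambda_hu\dd\nu(h).
\]
We write $\tau_hu(x):=u(x+h)-u(x)$.

\begin{theorem}\label{thm:global}
Let $p>1$, $s\in(0,1)$, and let $u$ be a finite energy solution to $(-\Delta_p)^su=f$ in $\R^n$. Then, for all $m$ as above, $\lambda>0$ and $1<\gamma\le2$,
\begin{equation}\label{est:global}
\big|\{|\mathcal L_mu|>\lambda\}\big|\le\frac8\lambda\|f\|_{L^1(\R^n)},\qquad
\|\mathcal L_mu\|^\gamma_{L^\gamma(\R^n)}\le\frac{4\gamma}{\gamma-1}\|f\|^\gamma_{L^\gamma(\R^n)} .
\end{equation}
If $f\in L^\gamma(\R^n)$, then for every bounded measurable $m$ the integrals $\int_{\varepsilon<|h|<1/\varepsilon}m\Lambda_hu\dd\nu$ converge in $L^\gamma(\R^n)$ as $\varepsilon\downarrow0$. For $m\equiv1$ the limit is $f$. If $f\in L^2(\R^n)$, then
\begin{equation}\label{bochner}
\int_{\R^n}f^2\dd x=\iiint\tau_kJ(\tau_hu)\;\tau_hJ(\tau_ku)\dd x\dd\nu(h)\dd\nu(k),
\end{equation}
and the integrand on the right is non-negative.
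\end{theorem}

\begin{remark}
The energy of $u$ does not enter \eqref{est:weak}. By Fatou's lemma, that estimate passes to solutions obtained as limits of approximations in the sense of \cite{KMS}. Thus it holds for a measure $f=\mu$, with $|\mu|(\overline B_{4R})/|B_{4R}|$ in place of the mean value of $|f|$.
\end{remark}

\begin{remark}
Neither $\sigma$ nor $q:=\gamma(p-1)$ can be increased in \eqref{est:main}. Indeed, for $0\ne\varphi\in C_0^\infty(B_1)$, the functions $r^{\sigma-n/q}\varphi(x/r)$ keep the right-hand side bounded as $r\downarrow0$, whereas their norms of higher order, or of order $\sigma$ and higher integrability, blow up.

For $\sigma\ge1$ we do not go beyond $\gamma=2$. If $\sigma>1$, the validity of \eqref{F} for all finite $\gamma$ would give $\nabla u\in C^{0,\alpha}_\loc$ for every $\alpha<\sigma-1$ when $f$ is bounded. To our knowledge this is open. Its local counterpart is, up to the endpoint, the $C^{p'}$-conjecture; see \cite{LL}. For $p<2$ we prove only Theorem~\ref{thm:global}.
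\end{remark}

\subsection{Brief background on second order estimates for local operators}
The theorem of Calder\'on and Zygmund \cite{CZ} bounds $D^2u$ by $\Delta u$ in $L^\gamma$, with a weak type bound for $\gamma=1$. For the $p$-Laplacian, the role of $D^2u$ is taken by the derivative of the flux $|\nabla u|^{p-2}\nabla u$. Cianchi and Maz'ya \cite{CM} showed that it is square integrable exactly when the datum is. For measure data, differentiability of the flux of any order below one was obtained in \cite{AKM}. Very recently, De Filippis, Kuusi and Mingione \cite{DKM} proved the full first order estimate for the flux, for $1<\gamma<2+\varepsilon$, together with the weak type endpoint. Our results are the nonlocal counterparts of \cite{CM,DKM}.

\subsection{Calder\'on--Zygmund theory in the nonlinear fractional case}
Higher differentiability for \eqref{eq} goes back to \cite{BL}, and explicit H\"older exponents to \cite{BLS}. For $p\ge2$, Diening and Nowak \cite{DN} obtained Sobolev estimates of orders below $\min\{1,\sigma\}$. In \cite{DKLN} it is shown, for $p\ge2$ and $\sigma>1$, that $f\in L^{p'}_\loc$ gives $u\in W^{\alpha,p}_\loc$ for all $\alpha<\sigma$. The starting point of the present work is the paper \cite{BDLM} by B\"ogelein, Duzaar, Liao and Moring, which transfers higher integrability from $f$ to $\nabla u$ when $\sigma>1$. The sharp gradient exponent was then found in \cite{BDLM2}. See \cite{SS} for the subquadratic case, \cite{GJS,GJ} for H\"older continuity of the gradient, and \cite{LZ} for gradient potential estimates.

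To our knowledge, no estimate of order $\sigma$ in terms of $\|f\|_{L^\gamma}$ was available for $p\neq2$. The case $\gamma=p'$ of Theorem~\ref{thm:main} is the endpoint of the result of \cite{DKLN}. For $\sigma>1$ and $1<\gamma\le2$ with $\gamma(sp-p+1)<n$, Sobolev's embedding turns \eqref{F} into the scaling-sharp integrability of $\nabla u$, with exponent $\frac{n\gamma(p-1)}{n-\gamma(sp-p+1)}$. For $p=2$, the $L^\gamma$-bound in Theorem~\ref{thm:global} is the multiplier theorem of Ba\~nuelos and Bogdan \cite{BB}, whose martingale proof relies on linearity.

\subsection{On the strategy of the proof}
We have $\Lambda_hu=\tau_{-h}J(\tau_hu)$, and finite differences commute. Two summations by parts therefore give
\[
\int\Lambda_hu\,\Lambda_ku\dd x=\int\tau_kJ(\tau_hu)\;\tau_hJ(\tau_ku)\dd x .
\]
Both factors on the right have the sign of $\tau_h\tau_ku$. So the building blocks of the operator cannot cancel each other in $L^2$, and \eqref{bochner} follows. Testing with monotone functions of $\tau_ku$ is familiar from \cite{BL,BLS}. There $k$ is fixed. Here we integrate in $k$ against the kernel itself, which makes the estimate close without loss.

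To descend to $L^1$ we use the idea of \cite{DKM} of comparing $u$ with the minimizer $v$ of an $L^1$-penalized energy. In the local case the derivatives of $u$ and $v$ agree on the set $\{u=v\}$. In the nonlocal case one has to control the influence of $\{u\ne v\}$ on that set. We show that the long-range part of the $L^1$-contraction inequality provides exactly this control. It replaces the Marcinkiewicz integral of the classical proof.

\subsection{Structure of the paper}
Notation and auxiliary results are collected in \S\,\ref{S:prelim}. The comparison function is constructed in \S\,\ref{S:comp}, and the second order energy estimates are derived in \S\,\ref{S:energy}. Both theorems are proved in \S\,\ref{S:proof}.

\section{Preliminaries}\label{S:prelim}
\subsection{Notation}
Constants $c$ may change from line to line. In \S\,\ref{S:local} and in the proof of Theorem~\ref{thm:main} they depend only on $n,p,s,\gamma$. Primes denote H\"older conjugates, $(u)_B$ is the mean value of $u$ on $B$, and $M$ is the Hardy--Littlewood maximal operator. Integrals without a domain are taken over $\R^n$. We set
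\[
[u]^p:=\iint|\tau_hu|^p\dd x\dd\nu(h),\qquad
\mathcal E(u,\varphi):=\iint J(\tau_hu)\,\tau_h\varphi\dd x\dd\nu(h).
\]
The space $L^{p-1}_{sp}(\R^n)$ consists of all $u$ with $\int|u|^{p-1}(1+|x|)^{-n-sp}\dd x<\infty$. For such $u$ we let
\[
\Tail(u;B_R(x_o))^{p-1}:=R^{sp}\!\!\int_{\R^n\setminus B_R(x_o)}\frac{|u|^{p-1}\dd x}{|x-x_o|^{n+sp}},\qquad
\mathbf T(u):=\int\frac{|u|^{p-1}\dd x}{(1+|x|)^{n+sp+s}} .
\]
The extra decay of the weight in $\mathbf T$ is needed in \S\,\ref{S:large}.

\begin{definition}
Let $f\in L^1_\loc(\Omega)$. A function $u\in W^{s,p}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ is a \emph{local weak solution} to \eqref{eq} if $\mathcal E(u,\varphi)=\int f\varphi\dd x$ for all $\varphi\in C_0^\infty(\Omega)$. It is a \emph{finite energy solution in $\R^n$} if this holds with $\Omega=\R^n$, and moreover $[u]<\infty$ and $f\in L^1(\R^n)+L^2(\R^n)$.
\end{definition}

By approximation, one may test with bounded $\varphi\in W^{s,p}(\R^n)$ compactly supported in $\Omega$ in the first case, and with $\varphi\in W^{s,p}\cap L^2\cap L^\infty(\R^n)$ in the second.

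\subsection{Algebraic inequalities}
For $t\ge1$ and $a,b\in\R$ we have, with $c=c(t)$,
\begin{equation}\label{alg}
\tfrac1c(|a|+|b|)^{t-1}|a-b|\le\big||a|^{t-1}a-|b|^{t-1}b\big|\le c(|a|+|b|)^{t-1}|a-b| .
\end{equation}
The operators $\tau_h$ commute, and $\tau_{-h}$ is the adjoint of $\tau_h$. Hence
\begin{equation}\label{parts}
\int\tau_{-h}A\;\tau_{-k}B\dd x=\int A\;\tau_h\tau_{-k}B\dd x=\int\tau_kA\;\tau_hB\dd x .
\end{equation}
For $a\ge0$ and $1<\gamma<2$, direct integration shows
\begin{equation}\label{layers}
\begin{aligned}
\int_0^\infty\min\{a,\lambda\}^2\lambda^{\gamma-3}\dd\lambda&=\frac{2a^\gamma}{\gamma(2-\gamma)},\\
\int_0^\infty\min\{a^2,\lambda a\}\lambda^{\gamma-3}\dd\lambda&=\frac{a^\gamma}{(\gamma-1)(2-\gamma)} .
\end{aligned}
\end{equation}
We also need the standard iteration lemma \cite[Lemma 6.1]{Giusti}.

\begin{lemma}\label{lem:iter}
Let $Z\ge0$ be bounded on $[2,\frac52]$, and suppose that $Z(r_1)\le\frac12Z(r_2)+A(r_2-r_1)^{-N}$ whenever $2\le r_1<r_2\le\frac52$. Then $Z(2)\le c(N)A$.
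\end{lemma}

\subsection{Fractional Sobolev spaces}
In this subsection $p\ge2$, $\gamma>1$ and $q=\gamma(p-1)$. For a ball $B$ and $i\in\{1,2\}$, let $\omega_i(v,r;B)$ be the supremum over $|h|\le r$ of the $L^q$-norm of $\tau_h^iv$ on $B\cap(B-ih)$. Define
\begin{align*}
\mathbf N_\alpha(v;B)&:=\|v\|_{L^q(B)}+\bigg[\int_0^1\Big(\frac{\omega_1(v,r;B)}{r^\alpha}\Big)^q\frac{\mathrm dr}r\bigg]^{\frac1q},&&0<\alpha<1,\\
\|v\|_{\alpha;B}&:=\|v\|_{L^q(B)}+\bigg[\int_0^1\Big(\frac{\omega_2(v,r;B)}{r^\alpha}\Big)^q\frac{\mathrm dr}r\bigg]^{\frac1q},&&0<\alpha<2 .
\end{align*}
Both quantities increase with $\alpha$ and with $B$, and $\mathbf N_\alpha$ is an equivalent norm on $W^{\alpha,q}(B)$.

\begin{lemma}\label{lem:besov}
Let $B$ have radius in $[2,3]$, and let $0<\theta<\alpha_o\le\alpha_1<1$. There exist $c\ge1$ and $\kappa\in(0,1)$, depending only on $n,p,q,\theta,\alpha_o,\alpha_1$, such that
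\begin{align}
\mathbf N_\alpha(v;B)&\le c\|v\|_{\alpha;B}&&\text{for }\alpha\in[\alpha_o,\alpha_1],\label{marchaud}\\
\mathbf N_\theta(v;B)&\le c\|v\|_{\alpha;B}^{1-\kappa}\|v\|^\kappa_{L^{p-1}(B)}&&\text{for }\alpha\in[\alpha_o,2).\label{interp}
\end{align}
\end{lemma}
\begin{proof}
Marchaud's inequality $\omega_1(r)\le cr\int_r^1\omega_2(z)z^{-2}\dd z+cr\|v\|_{L^q}$, see \cite{JS}, together with Hardy's inequality gives \eqref{marchaud}. The Gagliardo--Nirenberg inequality \cite{BM} between $W^{\alpha_o,q}$ and $L^{p-1}$ bounds the norm of $W^{(1-\kappa)\alpha_o,\tilde q}$, where $\frac1{\tilde q}=\frac{1-\kappa}q+\frac\kappa{p-1}$. For small $\kappa$ this space embeds into $W^{\theta,q}$. Now apply \eqref{marchaud} with $\alpha=\alpha_o$.
\end{proof}

The following facts are standard; see \cite[\S\S\,2.3, 2.4.6, 3.5.3]{Triebel} for the first three and \cite[Theorem 3]{CMS} for the last. We abbreviate
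\[
E(x,r):=r^{-sp}\fint_{B_r(x)}|u(y)-u(x)|^{p-1}\dd y .
\]
\begin{itemize}
\item[(F1)] Triebel--Lizorkin spaces, including $L^\gamma=F^0_{\gamma,2}$, are characterized by local means, i.e.\ by convolutions with $r^{-n}\phi(\cdot/r)$ for a suitable even $\phi\in C_0^\infty(B_1)$ with vanishing moments. Such a mean of $u$ at $x$ is bounded by $c\fint_{B_r(0)}|u(x+h)+u(x-h)-2u(x)|\dd h$. Consequently, \eqref{F} holds if $\mathcal G_Ru\in L^\gamma(B_R)$ for all balls $B_{4R}\Subset\Omega$.
\item[(F2)] If $\sigma<1$ and $u\in F^\sigma_{q,2(p-1)}(\R^n)$, then $\big(\int_0^4E(\cdot,r)^2\frac{\mathrm dr}r\big)^{1/2}\in L^\gamma(\R^n)$.
\item[(F3)] If $\gamma\ge2$ and $(P_i)_{i\ge0}$ are the Littlewood--Paley projections, then $\|\Phi\|_{L^{\gamma'}}^{\gamma'}\le c\sum_i\|P_i\Phi\|^{\gamma'}_{L^{\gamma'}}$.
\item[(F4)] For measurable $\Psi$ on $\R^n\times(0,\infty)$ we have $\|\mathcal A\Psi\|_{L^\gamma}\le c\|\mathcal C\Psi\|_{L^\gamma}$, where
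\[
\mathcal A\Psi(x)^2:=\int_0^\infty\!\!\fint_{B_r(x)}\Psi^2\dd z\frac{\mathrm dr}r,\qquad
\mathcal C\Psi(x)^2:=\sup_{B_\varrho(y)\ni x}\fint_{B_\varrho(y)}\int_0^\varrho\Psi^2\frac{\mathrm dr}r\dd z .
\]
\end{itemize}

\subsection{The inhomogeneous problem}
The next result, taken from \cite[Theorem 1.4]{BLS}, is used only to ensure that certain quantities are finite.

\begin{theorem}\label{thm:BLS}
If $p\ge2$ and $f\in L^\infty_\loc(\Omega)$, every local weak solution to \eqref{eq} belongs to $C^{0,\alpha}_\loc(\Omega)$ for all $\alpha<\min\{1,\sigma\}$.
\end{theorem}

If $u$ solves \eqref{eq} and $a\in\R$, then $u(x_o+R\,\cdot)-a$ solves the equation with datum $R^{sp}f(x_o+R\,\cdot)$. Hence it suffices to prove \eqref{est:main} and \eqref{est:weak} for $x_o=0$ and $R=1$, with $\mathbf T(u)$ in place of $\mathbf E$.

\section{Comparison estimates}\label{S:comp}
We treat two situations simultaneously:
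\begin{itemize}
\item[(G)] $p>1$, $D=\R^n$, and $u$ is a finite energy solution in $\R^n$;
\item[(L)] $p\ge2$, $D=B_4\Subset\Omega$, and $u$ is a local weak solution to \eqref{eq}.
\end{itemize}
Let $\mathcal D$ be the space of all $\varphi\in W^{s,p}\cap L^2\cap L^\infty(\R^n)$ that vanish outside $D$. These functions are admissible in the equation for $u$. For $\lambda>0$ we put
\[
\mathbf A_\lambda:=\int_D\min\{f^2,\lambda|f|\}\dd x<\infty .
\]

\begin{proposition}[nonlinear Calder\'on--Zygmund decomposition]\label{prop:CZ}
Assume {\rm(G)} or {\rm(L)}, and let $\lambda>0$. Then $u=v+w$, where $w\in W^{s,p}\cap L^1(\R^n)$ vanishes outside $D$, and $\mathcal E(v,\varphi)=\int_Dg\varphi\dd x$ for all $\varphi\in\mathcal D$, with
\begin{equation}\label{good}
|g|\le\lambda,\qquad\int_Dg^2\dd x\le2\mathbf A_\lambda,\qquad\int_D|g|^\gamma\dd x\le\int_D|f|^\gamma\dd x\quad\text{for }\gamma\ge2 .
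\end{equation}
Moreover, the set $\mathcal B:=\{w\ne0\}$ and the function
\[
\mathcal M(x):=2\int\big|J(\tau_hu(x))-J(\tau_hv(x))\big|\dd\nu(h)
\]
satisfy
\begin{equation}\label{bad}
\frac\lambda2|\mathcal B|+\int_{\R^n\setminus\mathcal B}\mathcal M\dd x\le\int_{D\cap\{|f|>\lambda/2\}}|f|\dd x\le\frac{2\mathbf A_\lambda}\lambda .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a regularized problem.} For $\delta\in(0,1]$ let $\beta_\delta(z):=\max\{-1,\min\{1,z/\delta\}\}$ and $b_\delta(z):=\int_0^z\beta_\delta$. Among the functions $w\in L^p_\loc(\R^n)$ that vanish outside $D$ and satisfy $[w]+\int b_\delta(w)\dd x<\infty$, we minimize
\[
\mathcal I_\delta(w):=\frac1p\iint\big(|\tau_hu-\tau_hw|^p-|\tau_hu|^p\big)\dd x\dd\nu(h)+\lambda\int b_\delta(w)\dd x .
\]
In case (G) the first term equals $\frac1p([u-w]^p-[u]^p)$. In case (L) it is finite, since $u\in W^{s,p}$ near $\overline D$ and $u\in L^{p-1}_{sp}(\R^n)$. It is then bounded below by $\frac1c[w]^p-\mathcal E(u,w)$, and $|\mathcal E(u,w)|\le C(u)[w]$.

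In both cases the functional is convex and coercive, so it has a minimizer $w_\delta$. Because $\mathcal I_\delta(0)=0$, the quantity $[w_\delta]+\int b_\delta(w_\delta)\dd x$ is bounded independently of $\delta$. With $v_\delta:=u-w_\delta$ and $g_\delta:=\lambda\beta_\delta(w_\delta)$, the Euler--Lagrange equation reads
\[
\mathcal E(v_\delta,\varphi)=\int g_\delta\varphi\dd x\qquad\text{for all }\varphi\in\mathcal D .
\]
Note that $g_\delta\in L^2\cap L^\infty$, as $\beta_\delta^2\le2b_\delta/\delta$.

\emph{Step 2: bounds for $g_\delta$.} Let $\vartheta\colon\R\to\R$ be bounded, Lipschitz, non-decreasing and zero near the origin. Then $\vartheta(w_\delta)\in\mathcal D$. Subtracting the two equations gives
\begin{equation}\label{accretive}
\int_D(f-g_\delta)\vartheta(w_\delta)\dd x=\iint\big(J(\tau_hu)-J(\tau_hv_\delta)\big)\,\tau_h\vartheta(w_\delta)\dd x\dd\nu(h).
\end{equation}
The integrand on the right is non-negative, since both factors have the sign of $\tau_hw_\delta$.

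We now use the convexity argument of Brezis and Strauss \cite{BS}. Let $j$ be even and convex, with $j(0)=0$ and $j'$ locally Lipschitz. Put $S_\varepsilon(z):=(|z|-\varepsilon)_+\sgn z$ and choose $\vartheta=j'(\lambda\beta_\delta\circ S_\varepsilon)$. Since $|\vartheta(w_\delta)|\le C|g_\delta|$, dominated convergence as $\varepsilon\downarrow0$ yields $\int_D(f-g_\delta)j'(g_\delta)\dd x\ge0$. By convexity,
\[
\int_Dj(g_\delta)\dd x\le\int_Dj(f)\dd x .
\]
We apply this with $j(z)=|z|^\gamma$, $\gamma\ge2$, and with the function that equals $z^2$ for $|z|\le\lambda$ and $2\lambda|z|-\lambda^2$ otherwise. The latter is at most $2\min\{z^2,\lambda|z|\}$. Thus $g_\delta$ satisfies \eqref{good}.

\emph{Step 3: the limit $\delta\downarrow0$.} Along a sequence, $w_\delta\to w$ in $L^p_\loc$ and a.e., and $g_\delta\rightharpoonup g$ in $L^2$. Then \eqref{good} holds, and $g=\lambda\sgn w$ a.e.\ on $\mathcal B$. By Fatou's lemma, $[w]<\infty$ and $w\in L^1$. Poincar\'e's inequality on unit cubes then gives $w\in L^p(\R^n)$.

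Let $v:=u-w$. The fluxes $J(\tau_hv_\delta)$ converge a.e. In case (G) they are bounded in $L^{p'}(\mathrm dx\dd\nu)$, hence converge weakly. In case (L) the same holds for pairs $(x,x+h)$ in a ball slightly larger than $D$. The remaining pairs are handled by \eqref{alg}, the convergence in $L^p(D)$, and $u\in L^{p-1}_{sp}(\R^n)$. Therefore $\mathcal E(v,\varphi)=\int g\varphi\dd x$ on $\mathcal D$, and \eqref{accretive} holds for $v,w,g$.

\emph{Step 4: the bad part.} Use \eqref{accretive} for $v,w,g$ with $\vartheta=\beta_\varepsilon\circ S_\varepsilon$. The left-hand side is at most
\[
\int_D(|f|-\lambda)|\vartheta(w)|\dd x\le\int_{D\cap\{|f|>\lambda/2\}}|f|\dd x-\frac\lambda2\int|\vartheta(w)|\dd x .
\]
Write $G:=J(\tau_hu)-J(\tau_hv)$. As $\varepsilon\downarrow0$, Fatou's lemma gives
\[
\frac\lambda2|\mathcal B|+\iint G\;\tau_h(\sgn w)\dd x\dd\nu(h)\le\int_{D\cap\{|f|>\lambda/2\}}|f|\dd x .
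\]
If $x\notin\mathcal B$, then $\tau_hw(x)=w(x+h)$. So the integrand equals $|G|$, and it vanishes unless $x+h\in\mathcal B$. By symmetry, the pairs with $x\in\mathcal B$ and $x+h\notin\mathcal B$ contribute the same amount. All other pairs contribute a non-negative amount. This proves \eqref{bad}.
\end{proof}

We record what $\mathcal M$ controls. For all $p>1$, the definition of $\Lambda_h$ shows
\begin{equation}\label{M1}
|\mathcal L_mu-\mathcal L_mv|\le\mathcal M .
\end{equation}
For $p\ge2$, inequality \eqref{alg} gives
\begin{equation}\label{M2}
\int|w(x+h)|^{p-1}\dd\nu(h)\le c\,\mathcal M(x)\qquad\text{for a.e.\ }x\notin\mathcal B .
\end{equation}
In case (L) we integrate \eqref{M2} over $B_5\setminus B_4$ and obtain from \eqref{bad}
\begin{equation}\label{M3}
\int|w|^{p-1}\dd x\le c\int_{B_4\cap\{|f|>\lambda/2\}}|f|\dd x .
\end{equation}

\section{Second order energy estimates}\label{S:energy}
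\subsection{The whole space}
\begin{proposition}\label{prop:L2}
Let $p>1$, and let $u$ be a finite energy solution in $\R^n$ with $f\in L^2(\R^n)$. Then \eqref{bochner} holds, and $\|\mathcal L_mu\|_{L^2}\le\|f\|_{L^2}$.
\end{proposition}

\begin{proof}
For $i\in\mathbb N$ let $J_i$ be the odd function with $J_i'=\min\{J',i\}\chi_{(-i,i)}$. It is bounded, Lipschitz and non-decreasing, and $|J_i(a)|\le C_i|a|^{p/2}$. Its increments increase to those of $J$ as $i\to\infty$. We have $\|\tau_ku\|_{L^p}\le c|k|^s[u]$ and $[\tau_ku]\le2[u]$. Therefore $B_k:=J_i(\tau_ku)$ lies in $W^{s,p}\cap L^2\cap L^\infty(\R^n)$, with norms locally bounded in $k$. Define
\begin{align*}
\Phi_m&:=\int m(k)\,\tau_{-k}B_k\dd\nu(k),\\
\mathbf Q_m&:=\iiint\tau_kJ(\tau_hu)\;\tau_hB_k\dd x\dd\nu(h)\,|m(k)|\dd\nu(k).
\end{align*}
The last integral is finite by H\"older's inequality. The three quantities $\tau_kB_h$, $\tau_hB_k$ and $\tau_kJ(\tau_hu)$ have the sign of $\tau_h\tau_ku$, and $|\tau_kB_h|\le|\tau_kJ(\tau_hu)|$. Hence \eqref{parts} implies
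\begin{equation}\label{PhiQ}
\|\Phi_m\|^2_{L^2}=\iiint m(h)m(k)\,\tau_kB_h\,\tau_hB_k\dd x\dd\nu(h)\dd\nu(k)\le\mathbf Q_m .
\end{equation}
Now test the equation with $\tau_{-k}B_k$ and integrate against $|m(k)|\dd\nu(k)$. By \eqref{parts} and \eqref{PhiQ} for $|m|$,
\[
\mathbf Q_m=\int f\,\Phi_{|m|}\dd x\le\|f\|_{L^2}\mathbf Q_m^{1/2},\qquad\text{so}\qquad\mathbf Q_m\le\|f\|_{L^2}^2 .
\]
As $i\to\infty$ we have $\Phi_m\to\mathcal L_mu$ a.e., which proves the bound for $\mathcal L_mu$.

Let $\mathbf Q$ be the right-hand side of \eqref{bochner}, and $m_\varepsilon:=\chi_{\{\varepsilon<|h|<1/\varepsilon\}}$. Monotone convergence in $i$ and $\varepsilon$ gives $\mathbf Q\le\|f\|^2_{L^2}$. On the other hand, \eqref{PhiQ} gives $\|\mathcal L_{m_\varepsilon}u\|^2_{L^2}\le\mathbf Q$, and $\mathcal L_{m_\varepsilon}u\to f$ in the sense of distributions. Hence $\|f\|_{L^2}^2\le\mathbf Q$.
\end{proof}

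\subsection{The local estimate}\label{S:local}
\begin{proposition}\label{prop:local}
Let $p\ge2$. Assume that $\gamma=2$, or that $\gamma>2$ and $\sigma<1$, and let $q=\gamma(p-1)$. If $v$ is a local weak solution in $B_4$ with datum $g\in L^\infty(B_4)$, then
\[
\|v\|^q_{\sigma;B_2}\le c\int_{B_4}|g|^\gamma\dd x+c\,\mathbf T(v)^\gamma .
\]
\end{proposition}

\begin{proof}
Put $t:=(\gamma-1)(p-1)\ge p-1$, so that $q=t+p-1$ and $\gamma't=q$. Fix exponents
\[
s\le\frac{\sigma t}{t+1}<\theta<\alpha_o<\min\{1,\sigma\}.
\]
This is possible because $\frac{\sigma t}{t+1}=s$ when $\gamma=2$. If $\gamma=2$, let $\beta:=\sigma$. If $\gamma>2$, let $\beta\in[\alpha_o,\sigma)$ be arbitrary; no constant will depend on it. Define
\[
\alpha:=\frac{sp+\beta t}q\in[\beta,\sigma],\qquad\mathrm d\tilde\nu(k):=\frac{\mathrm dk}{|k|^{n+\beta t}},\qquad Z(r):=\|v\|^q_{\alpha;B_r}.
\]
For $\gamma=2$ we have $\alpha=\sigma$ and $\tilde\nu=\nu$. For $\gamma>2$ we have $\alpha<\sigma$, so $Z(3)<\infty$ by Theorem~\ref{thm:BLS}.

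Let $2\le r_1<r_2\le3$ and $\varrho:=(r_2-r_1)/6$. Write $\mathbf N:=\mathbf N_\theta(v;B_{r_2})$, which is finite by Theorem~\ref{thm:BLS}. Choose $\eta\in C_0^\infty(B_{r_1+2\varrho})$ with $0\le\eta\le1$, $\eta=1$ on $B_{r_1+\varrho}$ and $|\nabla\eta|\le2/\varrho$. Let $\zeta:=\eta^2$.

\emph{Step 1: removing the long jumps.} For admissible $\varphi$ supported in $B_3$ with $\int\varphi\dd x=0$, the equation can be written as
\begin{equation}\label{trunc}
\int_{|h|<\varrho}\int J(\tau_hv)\,\tau_h\varphi\dd x\dd\nu(h)=\int\tilde g\varphi\dd x,
\end{equation}
where
\[
\tilde g(x):=g(x)-2\int_{|y-x|\ge\varrho}\frac{J(v(x)-v(y))}{|x-y|^{n+sp}}\dd y-2\int_{|y|>6}\frac{J(v(y))}{|y|^{n+sp}}\dd y .
\]
The last term is a constant, which $\varphi$ does not see. For $x\in B_3$ and $|y|>6$, the two kernels differ by at most $c|y|^{-n-sp-1}$. Moreover, \eqref{alg} and Young's inequality give
\[
|J(v(x)-v(y))+J(v(y))|\le c|v(x)|^{p-1}|y|^{s(p-2)}+c|v(y)|^{p-1}|y|^{-s}.
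\]
Therefore $|\tilde g|\le|g|+c\varrho^{-n-sp}(|v|^{p-1}+\mathbf T(v))$ in $B_3$, and
\begin{equation}\label{gtilde}
\|\tilde g\|_{L^\gamma(B_{r_2})}\le\|g\|_{L^\gamma(B_4)}+c\varrho^{-n-sp}\big(\mathbf N^{p-1}+\mathbf T(v)\big).
\end{equation}

\emph{Step 2: testing.} For $|h|,|k|<\varrho$ and $0<\varepsilon<\varrho$ we set
\[
A_h:=J(\tau_hv),\quad B_k:=|\tau_kv|^{t-1}\tau_kv,\quad F_k:=\zeta B_k,\quad\Phi:=\int_{\varepsilon<|k|<\varrho}\tau_{-k}F_k\dd\tilde\nu(k).
\]
Since $v$ is locally bounded, $\tau_{-k}F_k$ is admissible in \eqref{trunc}. Denote by $\mathrm d\mu$ the measure $\mathrm dx\dd\nu(h)\dd\tilde\nu(k)$ restricted to $|h|<\varrho$, $\varepsilon<|k|<\varrho$. Then
\begin{equation}\label{tested}
\int\tau_kA_h\;\tau_hF_k\dd\mu=\int\tilde g\,\Phi\dd x .
\end{equation}
Abbreviate
\[
a:=|\tau_hv(x)|+|\tau_hv(x+k)|,\qquad b:=|\tau_kv(x)|+|\tau_kv(x+h)|,\qquad z:=\tau_h\tau_kv(x).
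\]
Then $|z|\le\min\{a,b\}$. By \eqref{alg}, the product $\Gamma:=\tau_kA_h\,\tau_hB_k$ is comparable to $a^{p-2}b^{t-1}z^2$. In particular $\Gamma\ge|z|^q/c$.

Let $\zeta_h$ and $\overline B_k$ be the arithmetic means of the values of $\zeta$ and $B_k$ at $x$ and $x+h$. Then
\[
\tau_hF_k=\zeta_h\,\tau_hB_k+\tau_h\zeta\,\overline B_k,\qquad|\tau_h\zeta|\le2\zeta_h^{1/2}|\tau_h\eta| .
\]
Young's inequality yields
\begin{equation}\label{young}
|\tau_kA_h|\,|\tau_h\zeta|\,|\overline B_k|\le c\,a^{p-2}|z|\,\zeta_h^{1/2}|\tau_h\eta|\,b^t\le\tfrac12\zeta_h\Gamma+c|\tau_h\eta|^2a^{p-2}b^{t+1}.
\end{equation}
We introduce
\[
\mathbf Q:=\int\zeta_h\Gamma\dd\mu,\qquad\mathbf R:=\int|\tau_h\eta|^2a^{p-2}b^{t+1}\dd\mu .
\]
The first is finite because $\Gamma\le C(v)a^p$ and $v\in W^{s,p}(B_3)$. In the second, all points at which $v$ is evaluated lie in $B_{r_2}$. Since $(p-2)+(t+1)=q$, H\"older's inequality gives
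\begin{equation}\label{R}
\mathbf R\le\frac{c\,\mathbf N^q}{\varrho^2}\int_{|h|<\varrho}|h|^{2+\theta(p-2)}\dd\nu(h)\int_{|k|<\varrho}|k|^{\theta(t+1)}\dd\tilde\nu(k)\le\frac{c\,\mathbf N^q}{\varrho^2}.
\end{equation}
Here we used $2+\theta(p-2)>sp$ and $\theta(t+1)>\sigma t$. From \eqref{tested} and \eqref{young},
\begin{equation}\label{Q}
\tfrac12\mathbf Q\le\|\tilde g\|_{L^\gamma(B_{r_2})}\|\Phi\|_{L^{\gamma'}}+c\,\mathbf R .
\end{equation}

\emph{Step 3: the norm of $\Phi$ for $\gamma=2$.} Now $B_k=A_k$ and $t=p-1$. By \eqref{parts}, $\|\Phi\|_{L^2}^2$ is the integral of $\tau_kF_h\,\tau_hF_k$ over $\varepsilon<|h|,|k|<\varrho$. Expand both factors as in Step 2.
\begin{itemize}
\item The leading term is $\zeta_k\zeta_h\Gamma\le\zeta_h\Gamma$.
\item The two mixed terms are estimated by \eqref{young} and by its version with $h$ and $k$ interchanged.
\item The last term is at most $4|\tau_h\eta||\tau_k\eta|a^{p-1}b^{p-1}\le2|\tau_h\eta|^2a^{p-2}b^p+2|\tau_k\eta|^2b^{p-2}a^p$.
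\end{itemize}
By the symmetry in $h$ and $k$ we get $\|\Phi\|_{L^2}^2\le2\mathbf Q+c\,\mathbf R$. Inserting this in \eqref{Q} and absorbing, we find
\begin{equation}\label{Q2}
\mathbf Q\le c\|\tilde g\|^2_{L^2(B_{r_2})}+c\,\mathbf R .
\end{equation}

\emph{Step 4: the norm of $\Phi$ for $\gamma>2$.} Let
\[
\omega(r):=\omega_1(v,r;B_{r_2})+\frac r\varrho\|v\|_{L^q(B_{r_2})},\qquad a_j:=2^{j\beta}\omega(2^{-j})\quad(j\ge0).
\]
Since $\beta<\sigma<1$, inequality \eqref{marchaud} gives $\sum_ja_j^q\le c\varrho^{-q}Z(r_2)$. By \eqref{alg}, H\"older's inequality and $\gamma't=q$, we have for $|l|\le|k|<\varrho$
\[
\|F_k\|_{L^{\gamma'}}\le\omega(|k|)^t,\qquad\|\tau_lF_k\|_{L^{\gamma'}}\le c\,\omega(|k|)^{t-1}\omega(|l|).
\]
Let $\Phi_j$ be the part of $\Phi$ coming from $2^{-j-1}<|k|\le2^{-j}$. This shell has $\tilde\nu$-measure at most $c2^{j\beta t}$.

For $i\le j$ we use $\|P_i\tau_{-k}F\|_{L^{\gamma'}}\le c2^i|k|\|F\|_{L^{\gamma'}}$ and obtain $\|P_i\Phi_j\|_{L^{\gamma'}}\le c2^{i-j}a_j^t$. For $i>j$ we use $\|P_iF\|_{L^{\gamma'}}\le c\sup_{|l|\le2^{-i}}\|\tau_lF\|_{L^{\gamma'}}$ and obtain $\|P_i\Phi_j\|_{L^{\gamma'}}\le c2^{-\beta(i-j)}a_j^{t-1}a_i$. In both cases
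\[
\|P_i\Phi_j\|_{L^{\gamma'}}\le c\,2^{-\beta|i-j|}(a_i^t+a_j^t).
\]
Now (F3) and Young's inequality for series give
\[
\|\Phi\|_{L^{\gamma'}}^{\gamma'}\le c\sum_ja_j^q\le c\varrho^{-q}Z(r_2).
\]
Hence \eqref{Q} implies, for every $\delta\in(0,1)$,
\begin{equation}\label{Q3}
\mathbf Q\le\delta Z(r_2)+c(\delta)\varrho^{-t\gamma}\|\tilde g\|^\gamma_{L^\gamma(B_{r_2})}+c\,\mathbf R .
\end{equation}

\emph{Step 5: conclusion.} The bounds \eqref{R}, \eqref{Q2} and \eqref{Q3} do not depend on $\varepsilon$, so we let $\varepsilon\downarrow0$. Let $|h|\le r\le\varrho/2$ and $k,l\in B_r(0)$. Splitting $h=k+(h-k)=l+(h-l)$, we write $\tau_h^2v$ as a sum of four translates of mixed differences with increments shorter than $2r$. Averaging over $k$ and $l$ gives
\[
\omega_2(v,r;B_{r_1})^q\le\frac c{r^{2n}}\iint_{|k|,|l|<2r}\|\tau_l\tau_kv\|^q_{L^q(B_{r_1+\varrho})}\dd l\dd k .
\]
We integrate against $r^{-\alpha q-1}\dd r$. Since $\alpha q=sp+\beta t$, we have
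\[
\max\{|k|,|l|\}^{-2n-\alpha q}\le|l|^{-n-sp}|k|^{-n-\beta t}.
\]
Also $\zeta_l\ge\frac12$ on $B_{r_1+\varrho}$. For $r>\varrho/2$ we simply use $\omega_2\le4\mathbf N$. Altogether,
\[
Z(r_1)\le c\,\mathbf Q+c\varrho^{-2q}\mathbf N^q .
\]
For $\gamma=2$ this shows $Z(\frac52)<\infty$, by \eqref{Q2}. In both cases, \eqref{gtilde}, \eqref{R}, \eqref{Q2} and \eqref{Q3} with a small $\delta$ yield
\[
Z(r_1)\le\tfrac14Z(r_2)+c\varrho^{-N}\big(\|g\|^\gamma_{L^\gamma(B_4)}+\mathbf T(v)^\gamma+\mathbf N^q\big)
\]
for some $N=N(n,p,s,\gamma)$. By \eqref{interp} and Young's inequality,
\[
c\varrho^{-N}\mathbf N^q\le\tfrac14Z(r_2)+c\varrho^{-N/\kappa}\mathbf T(v)^\gamma .
\]
Lemma~\ref{lem:iter} now bounds $Z(2)$ as claimed. For $\gamma>2$ we finally let $\beta\uparrow\sigma$, so that $\alpha\uparrow\sigma$, and use monotone convergence.
\end{proof}

\begin{corollary}\label{cor:local}
Let $p\ge2$, $\sigma<1$, $\gamma\ge2$ and $q=\gamma(p-1)$. Let $u$ be a local weak solution to \eqref{eq} with $f\in L^\gamma_\loc(\Omega)$. For $B_{4r}(z)\Subset\Omega$ and $a\in\R$ we have
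\begin{multline*}
\bigg[\fint_{B_{2r}(z)}\int_{B_{2r}(z)}\frac{|u(x)-u(y)|^q}{|x-y|^{n+\sigma q}}\dd x\dd y\bigg]^{\frac1\gamma}\\
\le c\bigg[\fint_{B_{4r}(z)}|f|^\gamma\dd x\bigg]^{\frac1\gamma}+c\,r^s\int\frac{|u(y)-a|^{p-1}\dd y}{(r+|y-z|)^{n+sp+s}} .
\end{multline*}
\end{corollary}

\begin{proof}
By scaling, assume $z=0$, $r=1$ and $a=0$. Apply Proposition~\ref{prop:local} and \eqref{marchaud} to the function $v$ from Proposition~\ref{prop:CZ}, and recall \eqref{good}. By \eqref{M3}, $u-v\to0$ in $L^{p-1}$ as $\lambda\to\infty$. Fatou's lemma concludes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:global}}\label{S:proof}
\subsection{The estimate in the whole space}
Decompose $u=v+w$ by Proposition~\ref{prop:CZ} in case (G). Proposition~\ref{prop:L2} applies to $v$ and gives $\|\mathcal L_mv\|^2_{L^2}\le2\mathbf A_\lambda$. By \eqref{M1},
\[
\min\{|\mathcal L_mu|,\lambda\}^2\le2|\mathcal L_mv|^2+2\lambda\mathcal M .
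\]
We use this outside $\mathcal B$, and the bound $\lambda^2$ on $\mathcal B$. With \eqref{bad} we arrive at
\[
\int\min\{|\mathcal L_mu|,\lambda\}^2\dd x\le4\mathbf A_\lambda+\lambda^2|\mathcal B|+2\lambda\int_{\R^n\setminus\mathcal B}\mathcal M\dd x\le8\int\min\{f^2,\lambda|f|\}\dd x .
\]
The weak type bound in \eqref{est:global} follows at once. The strong bound follows from \eqref{layers} for $\gamma<2$. The case $\gamma=2$ and the identity \eqref{bochner} are contained in Proposition~\ref{prop:L2}.

Suppose that for some bounded $m$ the truncated integrals are not a Cauchy family in $L^\gamma$. We may assume $|m|\le1$. Then there are $m_j$, restrictions of $m$ to disjoint bounded sets away from the origin, with $\inf_j\|\mathcal L_{m_j}u\|_{L^\gamma}>0$. By \eqref{est:global}, all finite sums $\sum_j\pm\mathcal L_{m_j}u$ are uniformly bounded in $L^\gamma$. As $\gamma\le2$, the inequalities of Khintchine and Minkowski give $\sum_j\|\mathcal L_{m_j}u\|^2_{L^\gamma}<\infty$, a contradiction. For $m\equiv1$ the limit agrees with the distributional limit $f$. This proves Theorem~\ref{thm:global}.

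\subsection{The local estimate for $1\le\gamma\le2$}
Let $R=1$ and $x_o=0$, and decompose $u=v+w$ by Proposition~\ref{prop:CZ} in case (L). Put $\mathbf m:=\|f\|_{L^1(B_4)}+\mathbf T(u)$. By \eqref{M3} we have $\mathbf T(v)\le c\,\mathbf m$. Jensen's inequality, Proposition~\ref{prop:local} with exponent $2$, and \eqref{good} give
\[
\int_{B_1}(\mathcal G_1v)^2\dd x\le\|v\|^{2(p-1)}_{\sigma;B_2}\le c\,\mathbf A_\lambda+c\,\mathbf m^2 ,
\]
where the norm is taken with $q=2(p-1)$. For $x\notin\mathcal B$, the second difference of $w$ is $w(x+h)+w(x-h)$. So Minkowski's inequality and \eqref{M2} yield
\[
\mathcal G_1w(x)\le c\int|w(x+h)|^{p-1}\bigg[\int_{|h|}^\infty\frac{\mathrm dr}{r^{2n+2sp+1}}\bigg]^{\frac12}\dd h\le c\,\mathcal M(x).
\]
Hence $\mathcal G_1u\le c\,\mathcal G_1v+c\,\mathcal M$ on $B_1\setminus\mathcal B$. Arguing as in the previous subsection, we obtain
\begin{equation}\label{master}
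\int_{B_1}\min\{\mathcal G_1u,\lambda\}^2\dd x\le c\int_{B_4}\min\{f^2,\lambda|f|\}\dd x+c\min\{\mathbf m,\lambda\}^2 .
\end{equation}
Here we could replace $\mathbf m$ by $\min\{\mathbf m,\lambda\}$, because the left-hand side never exceeds $|B_1|\lambda^2$.

Dividing \eqref{master} by $\lambda$ gives \eqref{est:weak}. Integrating it with the help of \eqref{layers} gives \eqref{est:main} for $1<\gamma<2$. Letting $\lambda\to\infty$ gives the case $\gamma=2$. Finally, \eqref{F} follows from (F1).

\subsection{The local estimate for $\gamma>2$ and $\sigma<1$}\label{S:large}
Again let $R=1$ and $x_o=0$. Put $q=\gamma(p-1)$ and $\mathbf m:=\|f\|_{L^\gamma(B_4)}+\mathbf T(u)$, and define on $B_2$
\[
H(x):=\bigg[\int_{B_2}\frac{|u(x)-u(y)|^q}{|x-y|^{n+\sigma q}}\dd y\bigg]^{\frac1\gamma}+|u(x)|^{p-1}+\mathbf T(u).
\]
Corollary~\ref{cor:local} and Poincar\'e's inequality show that $\|H\|_{L^\gamma(B_2)}\le c\,\mathbf m$. Apply H\"older's inequality on $B_2$, using $\sigma q=\gamma sp$, and estimate the rest of the integral directly. For $x\in B_{3/2}$ and $r\le1$ this gives
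\begin{equation}\label{H}
r^s\int\frac{|u(y)-u(x)|^{p-1}}{(r+|y-x|)^{n+sp+s}}\dd y\le c\,H(x).
\end{equation}
Let $r_o:=\frac1{64}$ and
\begin{align*}
e(x,r)&:=r^{-sp}\fint_{B_r(x)}\fint_{B_r(x)}|u(y)-u(y')|^{p-1}\dd y\dd y',\\
\Psi(z,r)&:=e(z,2r)\,\chi_{B_{1+r_o}}(z)\,\chi_{(0,r_o)}(r).
\end{align*}
At a Lebesgue point $x$, telescoping the mean values gives
\[
E(x,r)^{\frac1{p-1}}\le c\sum_{j\ge0}2^{-j\sigma}e(x,2^{-j}r)^{\frac1{p-1}}.
\]
Moreover $e(x,r)\le c\,e(z,2r)$ for $z\in B_r(x)$. By Minkowski's inequality in $L^{2(p-1)}(\mathrm dr/r)$, we get on $B_1$
\begin{equation}\label{GA}
\mathcal G_1u\le c\bigg[\int_0^{r_o}e(\cdot,r)^2\frac{\mathrm dr}r\bigg]^{\frac12}+cH\le c\,\mathcal A\Psi+cH .
\end{equation}

It remains to estimate $\mathcal C\Psi$. Let $B_\varrho(y)\ni x$ be a ball that meets $B_{1+r_o}$, with $\varrho\le r_o$. Jensen's inequality and Fubini's theorem give
\[
\fint_{B_\varrho(y)}\int_0^\varrho\Psi^2\frac{\mathrm dr}r\dd z\le c\fint_{B_{4\varrho}(y)}\int_{B_{4\varrho}(y)}\frac{|u(z)-u(z')|^{2(p-1)}}{|z-z'|^{n+2sp}}\dd z\dd z' .
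\]
We apply Corollary~\ref{cor:local} with exponent $2$, radius $2\varrho$ and $a=u(x)$, and then \eqref{H}. This bounds the right-hand side by $cM(f^2\chi_{B_4})(x)+cH(x)^2$. For $\varrho>r_o$ we use $\iint\Psi^2\dd z\frac{\mathrm dr}r\le c\,\mathbf m^2$, which follows in the same way from Corollary~\ref{cor:local} with radius $1$ and $a=0$. Therefore
\[
\mathcal C\Psi\le c\,M(f^2\chi_{B_4})^{1/2}+cH\chi_{B_2}+c\,\mathbf m\,(1+|\cdot|)^{-n/2}.
\]
Since $\gamma>2$, the right-hand side has $L^\gamma(\R^n)$-norm at most $c\,\mathbf m$. Now (F4) and \eqref{GA} yield \eqref{est:main}, and (F1) yields \eqref{F}.

\subsection{The converse}
Let $\sigma<1$ and $1<\gamma<\infty$, and assume \eqref{F}. Multiplying $u$ by a cut-off function $\chi$ changes $(-\Delta_p)^su$, in the interior of $\{\chi=1\}$, by a function locally bounded by $C(1+|u|^{p-1})\in L^\gamma_\loc$. So we may assume $u\in F^\sigma_{q,2(p-1)}(\R^n)\cap W^{s,p}(\R^n)$. By (F2), the functions $E_j:=E(\cdot,2^{1-j})$ satisfy $(\sum_{j\ge0}E_j^2)^{1/2}\in L^\gamma(\R^n)$.

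Write $|h|^{-n-sp}=\sum_{j\ge0}K_j(h)$ with smooth even functions $K_j\ge0$. Here $K_0$ vanishes near the origin. For $j\ge1$, $K_j$ is supported in $\{2^{-j-2}<|h|<2^{-j}\}$ and $K_j+2^{-j}|\nabla K_j|\le c2^{j(n+sp)}$. In the sense of distributions,
\[
(-\Delta_p)^su=\sum_{j\ge0}f_j,\qquad f_j(x):=2\int J(u(x)-u(y))K_j(x-y)\dd y .
\]
Clearly $f_0\in L^\gamma$. Let $\phi_i$, $i\ge0$, be the kernels of the local means in (F1) at scale $2^{-i}$. They have mean zero for $i\ge1$.

Let $j\ge1$ and $i\le j$. Moving $\tau_h$ onto $\phi_i$, as in the weak formulation, gives $|\phi_i*f_j|\le c2^{i-j}ME_j$.

Now let $i>j$, $|z-x|<2^{-i}$ and $d:=|u(z)-u(x)|$. By \eqref{alg} and H\"older's inequality,
\[
|f_j(z)-f_j(x)|\le c\,2^{jsp}d^{p-1}+c\,2^{j\sigma}d\,E_j(x)^{\frac{p-2}{p-1}}+c\,2^{j-i}E_j(x).
\]
The mean value of $d^{p-1}$ over $z\in B_{2^{-i}}(x)$ is at most $c2^{-isp}E_i(x)$. Since $\sigma\le\min\{1,sp\}$, we obtain $|\phi_i*f_j|\le c2^{-\sigma(i-j)}(E_i+E_j)$.

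Thus $|\phi_i*f_j|\le c2^{-\sigma|i-j|}(ME_i+ME_j)$ for all $i\ge0$ and $j\ge1$. Young's inequality for series and the Fefferman--Stein maximal inequality give
\[
\bigg\|\Big(\sum_i\Big|\phi_i*\sum_{j\ge1}f_j\Big|^2\Big)^{\frac12}\bigg\|_{L^\gamma}\le c\bigg\|\Big(\sum_jE_j^2\Big)^{\frac12}\bigg\|_{L^\gamma}<\infty .
\]
By (F1), $(-\Delta_p)^su\in L^\gamma(\R^n)$. The proof of Theorem~\ref{thm:main} is complete.\qed

\end{document}
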